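\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{T_{\rm mix}}
\newcommand{\PCM}{P_{\textsc{cm}}}
\newcommand{\PSW}{P_{\textsc{sw}}}
\newcommand{\sub}{\sqsubseteq}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Optimal mixing of the Chayes--Machta dynamics on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{Chayes--Machta} dynamics is the standard cluster algorithm for the random-cluster model with a real parameter $q>1$. For non-integer $q$ there is no underlying spin system, and the known bounds on its mixing time on the lattice are polynomial in the volume. We show that, in every dimension and for every $p<p_c(q)$, it mixes in $O(\log n)$ steps on every $n$-vertex subgraph of $\Z^d$, and that this is tight on cubes. In fact each step contracts relative entropy by a constant factor. The proof rests on a one-sided form of the spin/edge factorization of entropy of Blanca, Caputo, Parisi, Sinclair and Vigoda, which we establish without assuming strong spatial mixing. The same factorization yields a uniform log-Sobolev inequality for the subcritical random-cluster measure at all real $q>1$. It also yields $O(\log n)$ mixing of the Swendsen--Wang dynamics in $\Z^2$, with monochromatic boundary, at every temperature below the critical one.
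\end{abstract}

\section{Introduction}

The random-cluster model is a common generalization of percolation and the ferromagnetic Ising and Potts models. Given a finite graph $G=(V,E)$ and parameters $p\in(0,1)$ and $q\ge1$, it assigns to each set $A\subseteq E$ of \emph{open} edges the probability
\begin{equation}\label{eq:rc}
\rho(A)=\rho_G(A):=\frac1{Z(G)}\Big(\frac p{1-p}\Big)^{|A|}q^{c(A)} .
\end{equation}
Here $c(A)$ is the number of \emph{clusters}, that is, connected components of $(V,A)$, including isolated vertices. For integer $q$ this is a representation of the $q$-state Potts model. For other values of $q$ there is no such spin system, and the conditional law of an edge can depend on edges arbitrarily far away.

Throughout, $G$ is a finite subgraph of $\Z^d$ with $d\ge2$, and $n=|V|$. We write $p_c(q)$ for the percolation threshold of the model on $\Z^d$.

The \emph{Chayes--Machta (CM)} dynamics~\cite{CM} extends the Swendsen--Wang (SW) algorithm to all real $q\ge1$, and is widely used in simulations; see, e.g.,~\cite{Deng}. One step from a configuration $A$ is as follows:
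\begin{enumerate}
\item Declare each cluster of $A$ \emph{active}, independently, with probability $1/q$.
\item Delete all the edges of the active clusters.
\item Open each edge of $G$ with two active endpoints, independently, with probability $p$.
\end{enumerate}
The chain is reversible with respect to $\rho$. Its \emph{mixing time} $\tmix(CM)$ is the number of steps needed to come within total variation distance $1/4$ of $\rho$ from the worst initial state.

On the complete graph, the CM dynamics mixes in $\Theta(\log n)$ steps outside a critical window~\cite{BS15}. On the lattice, the order of its mixing time has remained open. The single-edge Glauber dynamics mixes in $O(n\log n)$ steps for $p\ne p_c(q)$ in $\Z^2$~\cite{BS17}, and for $p<p_c(q)$ in higher dimensions~\cite{GS}. Those proofs use a monotone coupling, which is not available for the CM dynamics. To our knowledge, the best bounds for CM throughout the subcritical phase come from comparing its spectral gap with that of the Glauber dynamics~\cite{Ullrich,BS15}. They are of order $n^2$, up to logarithmic factors.

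More is known about the SW dynamics, where $q$ is an integer. Blanca, Caputo, Parisi, Sinclair and Vigoda~\cite{BCPSV} proved $O(\log n)$ mixing on cubes of $\Z^d$ whenever the Potts model has strong spatial mixing. Bounds of the same order have since been obtained under spectral independence~\cite{BCCPSV}, for the Ising model in a field~\cite{CJMYZ}, and on random regular graphs throughout uniqueness~\cite{BGPZ}. Our main result determines the order of the mixing time of the CM dynamics for all real $q>1$, in the whole subcritical phase.

\begin{theorem}\label{thm:main}
For all $d\ge2$, all real $q>1$ and all $p<p_c(q)$, there exists $\delta>0$ such that, for every finite subgraph $G$ of $\Z^d$ and every distribution $\zeta$ on its edge configurations,
\begin{equation}\label{eq:decay}
H(\zeta\PCM\mid\rho)\le(1-\delta)\,H(\zeta\mid\rho).
\end{equation}
Hence $\tmix(CM)=O(\log n)$. If $G$ is a cube, then $\tmix(CM)=\Theta(\log n)$.
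\end{theorem}

Here $\PCM$ is the transition matrix and $H(\cdot\mid\cdot)$ is relative entropy. The shape of $G$ is arbitrary, but the boundary condition is the free one of~\eqref{eq:rc}. Some restriction on boundary conditions is to be expected, since arbitrary wirings of the boundary can make random-cluster dynamics exponentially slow~\cite{BGV}. We do not treat the CM dynamics for $p\ge p_c(q)$.

\subsection{A one-sided factorization of entropy}

The idea that we take from~\cite{BCPSV} is to view a cluster algorithm as alternating between two variables in a joint space, and to factorize entropy between them. We attach to $A$ a random \emph{decoration} $X$ of one of two kinds.

\begin{itemize}
\item \emph{Freezing} ($q>1$ real). Here $X$ is the subgraph formed by the inactive clusters. We also call it the \emph{marked subgraph}.
\item \emph{Flow} ($q\ge2$ an integer). Fix an orientation of the edges. A flow is a divergence-free function $E\to\Z/q\Z$, and $X$ is uniform among the flows that vanish outside $A$. The \emph{marked subgraph} consists of the edges where $X\neq0$, together with their endpoints.
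\end{itemize}
The first decoration underlies the CM dynamics. The second is the loop-cluster coupling of~\cite{GJ,ZMED}, and is needed only for Theorem~\ref{thm:sw} below. In both cases $\nu$ denotes the joint law of $(A,X)$ when $A\sim\rho$. We write $\Ent_\rho(f)=\rho[f\log(f/\rho[f])]$, and $\Ent_\nu(f\mid X)$ for the entropy of $f$ under $\nu(\cdot\mid X)$.

\begin{definition}
\emph{Edge factorization} holds with constant $C$ if, for every nonnegative function $f$ of $A$ alone,
\[
\Ent_\rho(f)\le C\,\nu[\Ent_\nu(f\mid X)].
\]
\end{definition}

The spin/edge factorization of~\cite{BCPSV} is a symmetric inequality for functions of both variables. Its analogue is false for the CM dynamics (Remark~\ref{rmk:twosided}), but the one-sided version holds, and is all that we need.

\begin{theorem}\label{thm:fact}
For either decoration and all $p<p_c(q)$, edge factorization holds on all finite subgraphs of $\Z^d$ with a constant $C=C(d,p,q)$.
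\end{theorem}

\begin{lemma}\label{lem:mix}
Edge factorization with constant $C$ for the freezing decoration implies~\eqref{eq:decay} with $\delta=1/C$, and hence $\tmix(CM)=O(C\log n)$.
\end{lemma}

\subsection{The grid factorization}

In~\cite{BCPSV}, conditioning on the even spins makes the joint measure a product. A local factorization then tensorizes, and the problem reduces to the even/odd factorization of Caputo and Parisi~\cite{CP}. We follow the same plan with a different conditioning.

Fix an integer $r\ge2$, and let $s$ be uniform in $(\Z/r\Z)^d$ and independent of $(A,X)$. The \emph{grid} is
\[
\Gamma_s=\{v\in\Z^d:\ v_i\equiv s_i \ (\mathrm{mod}\ r)\text{ for some }i\},
\]
and the components of its complement are called \emph{cells}. Let $R$ be the union of those components of the marked subgraph that meet $\Gamma_s$, and set
\[
Y=(s,\ \text{the restriction of $X$ to $R$}).
\]
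We keep the symbol $\nu$ for the joint law of all these variables.

\begin{definition}
\emph{Grid factorization} holds with mesh $r$ and constant $C$ if $\Ent_\rho(f)\le C\,\nu[\Ent_\nu(f\mid Y)]$ for every nonnegative function $f$ of $A$.
\end{definition}

Theorem~\ref{thm:fact} is the combination of the next two statements.

\begin{lemma}\label{lem:compare}
Grid factorization with mesh $r$ and constant $C$ implies edge factorization with constant $q^{dr^d}C$.
\end{lemma}

\begin{lemma}\label{lem:grid}
For either decoration and all $p<p_c(q)$, there exist $r$ and $C$ such that grid factorization holds on all finite subgraphs of $\Z^d$.
\end{lemma}

Most of the work lies in Lemma~\ref{lem:grid}. The results of~\cite{CP} do not apply, because $\rho$ is not a Markov random field and $Y$ may reveal clusters of any size. We use the halving recursion familiar from~\cite{Cesi,CP}, with two new ingredients. The first is a lower bound on the entropy lost by large clusters, proportional to their size (Lemma~\ref{lem:large}). The second is a general fact: an entropy contraction with a small additive error implies one with no error, at almost the same rate (Lemma~\ref{lem:tight}).

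\subsection{Further results}

Let $\Var_e$ denote the variance under $\rho$ conditional on all edges other than $e$.

\begin{theorem}\label{thm:lsi}
For all $d\ge2$, all real $q>1$ and all $p<p_c(q)$, there exists $C$ such that on every finite subgraph of $\Z^d$, for all $f\ge0$,
\[
\Ent_\rho(f)\le C\sum_{e\in E}\rho\big[\Var_e(\sqrt f)\big].
\]
Thus the random-cluster Glauber dynamics has log-Sobolev constant $\Omega(1/n)$.
\end{theorem}

For integer $q$, on cubes and under strong spatial mixing, this follows from~\cite{BCPSV}. The flow decoration and planar duality give a result at low temperature.

\begin{theorem}\label{thm:sw}
Let $q\ge2$ be an integer and $\beta>\beta_c(q)=\log(1+\sqrt q)$. On $n$-vertex squares of $\Z^2$ with a monochromatic boundary condition, the SW dynamics for the Potts model contracts relative entropy by a factor $1-\delta(\beta,q)<1$ in each step. Hence $\tmix(SW)=O(\log n)$.
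\end{theorem}

In this setting~\cite{BCPSV} gives $O(n\log n)$ and leaves the logarithmic bound open. Sublinear bounds were known for $q=2$ and large $\beta$~\cite{Mar}.

\medskip\noindent\textbf{Organization of the paper:}
Section~\ref{sec:back} collects the standard facts that we use. Lemmas~\ref{lem:mix} and~\ref{lem:compare} are proved in Sections~\ref{sec:mix} and~\ref{sec:joint}. Section~\ref{sec:grid} proves Lemma~\ref{lem:grid} and deduces the main results. The lower bound is in Section~\ref{sec:lower}, and Theorems~\ref{thm:lsi} and~\ref{thm:sw} are proved in Section~\ref{sec:other}.

\section{Background}\label{sec:back}

Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on $d,p,q$ and may change from line to line. In particular, they do not depend on the mesh $r$. Distances are measured in the $\ell^\infty$ norm.

\subsection{The subcritical random-cluster model}

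Given all other edges, an edge is open with probability $p$ if its endpoints are otherwise connected, and with probability
\[
\hat p=\frac{p}{p+q(1-p)}\le p
\]
if they are not. For a box $B$, let $\rho^1_B$ be the \emph{wired} measure, in which all the boundary vertices of $B$ count as connected. We use the FKG inequality and the following consequences of Holley's criterion~\cite[Chapters 2--4]{Grimmett}. The measure $\rho_G$ is stochastically increasing in $G$, and $\rho^1_B$ is stochastically increasing in $p$. Under any boundary condition, the random-cluster measure on a subgraph of $B$ is stochastically dominated by $\rho^1_B$.

The assumption $p<p_c(q)$ enters only through the following theorem of Duminil-Copin, Raoufi and Tassion.

\begin{theorem}[Theorem 1.2 in~\cite{DRT}]\label{thm:drt}
For $q\ge1$ and $p<p_c(q)$ there exists $\gamma>0$ such that, for all $k\ge1$ and $B=[-k,k]^d$, one has $\rho^1_B(0\leftrightarrow\partial B)\le e^{-\gamma k}$.
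\end{theorem}

For a subgraph $L$ of $G$, we write $L\sub A$ if every component of $L$ is a cluster of $A$, with the same edges. Let $G\setminus L$ be $G$ with the vertices of $L$ deleted. By~\eqref{eq:rc}, conditionally on $L\sub A$ the rest of $A$ has law $\rho_{G\setminus L}$, and
\begin{equation}\label{eq:present}
\rho_G(L\sub A)=\Big(\frac p{1-p}\Big)^{|E(L)|}q^{c(L)}\,\frac{Z(G\setminus L)}{Z(G)} .
\end{equation}
This event fixes at most $2d|V(L)|$ edges, so
\begin{equation}\label{eq:finite}
\rho_G(L\sub A)\ge\min\{\hat p,1-p\}^{2d|V(L)|}.
\end{equation}

\begin{lemma}\label{lem:ratio}
Let $p<p_c(q)$, and let $L_1,\dots,L_M$ be subgraphs of $G$ at mutual distance at least $\ell\ge1$. Then
\[
\rho_G(L_j\sub A\text{ for all }j)\le(1-e^{-\gamma\ell})^{-|V|}\prod_j\rho_G(L_j\sub A).
\]
\end{lemma}

\begin{proof}
Let $L=L_j$ and $L'=\bigcup_{i<j}L_i$. List the vertices of $L$ as $v_1,v_2,\dots$ and put $G_i=G\setminus\{v_1,\dots,v_{i-1}\}$. By~\eqref{eq:present} and telescoping,
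\[
\frac{\rho_G(L\sub A\mid L'\sub A)}{\rho_G(L\sub A)}
=\prod_i\frac{\rho_{G_i\setminus L'}(v_i\text{ is isolated})}{\rho_{G_i}(v_i\text{ is isolated})}.
\]
Under $\rho_{G_i}$, reveal the clusters that meet $V(L')$. By Theorem~\ref{thm:drt} they miss $v_i$ with probability at least $1-e^{-\gamma\ell}$. What remains is the random-cluster measure on a subgraph of $G_i\setminus L'$, and being isolated is a decreasing event. So each factor is at most $(1-e^{-\gamma\ell})^{-1}$. Now multiply over $j$.
\end{proof}

\subsection{Channels and loss of entropy}

Consider a \emph{channel} $A\to W$, that is, a Markov kernel between finite sets, together with a positive reference law $\rho$ for the input. Write $\P_\zeta$ for the joint law when $A\sim\zeta$, and $\zeta_W$ for the resulting law of $W$. The \emph{loss} of $\zeta=f\rho$ is
\begin{equation}\label{eq:loss}
\Delta(\zeta):=H(\zeta\mid\rho)-H(\zeta_W\mid\rho_W)
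=\E_\zeta\Big[\log\frac{\P_\zeta(A\mid W)}{\P_\rho(A\mid W)}\Big]
=\E_\rho\big[\Ent_{\P_\rho}(f\mid W)\big].
\end{equation}
The \emph{rate} of the channel is the largest $\delta\le1$ such that $\Delta(\zeta)\ge\delta H(\zeta\mid\rho)$ for all $\zeta$. Edge and grid factorization say that the channels $A\to X$ and $A\to Y$ have rate at least $1/C$.

If some output has probability at least $\alpha$ from every input, then the rate is at least $\alpha$, by convexity of relative entropy. We also need the tensorization of rates, which goes back to~\cite{AG}, in a form that allows shared randomness.

\begin{lemma}\label{lem:tensor}
Let $A=(A_i)$ and $\rho=\bigotimes_i\rho_i$, and let $s$ be independent of $A$. Suppose that, given $(A,s)$, the variables $W_i$ are independent and the law of $W_i$ depends only on $(A_i,s)$. If each channel $A_i\to(s,W_i)$ has rate at least $\delta$, then so does $A\to(s,W)$, where $W=(W_i)$.
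\end{lemma}

\begin{proof}
The measure $\P_\rho(A\mid s,W)$ is the product of the measures $\P_\rho(A_i\mid s,W_i)$. By the chain rule, and then by convexity,
\begin{align*}
\Delta(\zeta)&=\sum_i\E_\zeta\,H\big(\P_\zeta(A_i\mid A_{<i},s,W)\,\big|\,\P_\rho(A_i\mid s,W_i)\big)\\
&\ge\sum_i\E_\zeta\,H\big(\P_\zeta(A_i\mid A_{<i},s,W_i)\,\big|\,\P_\rho(A_i\mid s,W_i)\big).
\end{align*}
The $i$-th term is the mean loss of $\zeta(A_i\mid A_{<i})$ in the $i$-th channel. It is therefore at least $\delta\,\E_\zeta H(\zeta(A_i\mid A_{<i})\mid\rho_i)$, and these quantities sum to $\delta H(\zeta\mid\rho)$.
\end{proof}

\section{Edge factorization implies fast mixing: proof of Lemma~\ref{lem:mix}}\label{sec:mix}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
For the freezing decoration, $\nu(A,X)$ is proportional to
\begin{equation}\label{eq:jointcm}
\Big(\frac p{1-p}\Big)^{|A|}(q-1)^{c(X)}\,\mathbf 1(X\sub A).
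\end{equation}
Given $X$, the rest of $A$ is thus Bernoulli$(p)$ percolation on $G\setminus X$. So a CM step samples $X$ from $\nu(\cdot\mid A)$, and then a new configuration from $\nu(\cdot\mid X)$. The second half-step cannot increase relative entropy. Hence, by~\eqref{eq:loss},
\[
H(\zeta\PCM\mid\rho)\le H(\zeta_X\mid\rho_X)\le(1-1/C)\,H(\zeta\mid\rho).
\]
By~\eqref{eq:finite}, every initial state has relative entropy $O(n)$. Pinsker's inequality now gives the bound on the mixing time.
\end{proof}

\begin{remark}\label{rmk:twosided}
The symmetric inequality $\Ent_\nu(f)\le C\,\nu[\Ent_\nu(f\mid X)+\Ent_\nu(f\mid A)]$ does not hold with a uniform constant. Let $f$ be the indicator that a given path with $k$ edges is an inactive cluster. The left side is at least $\nu[f]\,k\log(1/p)$, while the right side equals $C\nu[f]\log\frac q{q-1}$. The reason is that a cluster of any size survives a step with probability at least $1-1/q$.
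\end{remark}

\section{Factorization in the joint space: proof of Lemma~\ref{lem:compare}}\label{sec:joint}

Both decorations have the following two properties.
\begin{itemize}
\item[(D1)] Given $A$, the clusters are decorated independently, each according to a law that depends only on that cluster.
\item[(D2)] Given $A$, any $k$ edges of $A$ are all unmarked with probability at least $q^{-k}$.
\end{itemize}
For flows, (D2) holds because restriction to $k$ edges is a homomorphism into a group of order $q^k$. Also, exactly $q^{|A|-|V|+c(A)}$ flows vanish outside $A$. So for the flow decoration $\nu(A,X)$ is proportional to
\begin{equation}\label{eq:jointflow}
\Big(\frac{\hat p}{1-\hat p}\Big)^{|A|}\,\mathbf 1(X\text{ is a flow vanishing outside }A).
\end{equation}

The next lemma describes the effect of conditioning on $Y$. We write $A-R$ for the set of open edges that are not in $R$.

\begin{lemma}\label{lem:cond}
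The following hold for every value of $Y$.
\begin{enumerate}
\item Under $\nu(\cdot\mid Y)$, the undetermined part of $(A,X)$ splits into independent pairs $(A_i,X_i)$, one for each cell, and some further independent edges. Given $A_i$, the decoration $X_i$ marks nothing with probability at least $q^{-dr^d}$.
\item Let $B$ be a box that misses the grid. Given $Y$ and the states of all edges not contained in $B$, the restriction of $A-R$ to $B$ is stochastically dominated by $\rho^1_B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider freezing first. Then $Y$ determines all edges with an endpoint in $R$. On $G\setminus R$ the conditional law is~\eqref{eq:jointcm}, restricted to the pairs in which all grid vertices are active. Every remaining inactive cluster lies inside a cell. Let $X_i$ consist of those in cell $i$, and let $A_i$ be the state of the edges of $G\setminus R$ with an endpoint in cell $i$. No edge joins two cells, so the weight and the constraints factorize. The edges with both endpoints on the grid are independent Bernoulli$(p)$ variables. Given $A_i$, at most $r^d$ clusters lie inside the cell, and they are active independently with probability $1/q$. This proves part 1. Summing over the $X_i$ shows that $A-R$ has the random-cluster law on $G\setminus R$ with all grid vertices wired together.

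Now consider flows. Let $G'$ be $G$ with the vertices of $R$ and of the grid deleted. The flows compatible with $Y$ are exactly the sums of the revealed flow and a flow on $G'$. By~\eqref{eq:jointflow}, the conditional law is the joint measure on $G'$, together with independent Bernoulli$(\hat p)$ variables for the edges that are in neither $G'$ nor $R$. Each component of $G'$ lies in a cell, so part 1 follows from (D2).

In both cases, consider an edge of $B$ and condition on all other edges. It belongs to $A-R$ with probability at most $p$. This probability exceeds $\hat p$ only if its endpoints are joined to each other, or are both joined to $\partial B$, by other edges of $A-R$ in $B$. Holley's criterion gives part 2.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
By part 1 of Lemma~\ref{lem:cond}, under $\nu(\cdot\mid Y)$ each channel $A_i\to X_i$ has rate at least $q^{-dr^d}$. The further edges have constant output, and so have rate $1$. Lemma~\ref{lem:tensor} gives, for every $f\ge0$ that depends only on $A$,
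\[
\Ent_\nu(f\mid Y)\le q^{dr^d}\,\nu\big[\Ent_\nu(f\mid s,X)\,\big|\,Y\big].
\]
Since $s$ is independent of $(A,X)$, taking expectations finishes the proof.
\end{proof}

\section{Grid factorization in the subcritical phase}\label{sec:grid}

In this section $p<p_c(q)$. We write $\Delta_G$ and $\delta(G)$ for the loss and the rate of the channel $A\to Y$ on $G$, and we put $H_G(\zeta)=H(\zeta\mid\rho_G)$.

\subsection{Proof of Lemma~\ref{lem:grid}}

\noindent\textbf{Overview.} Revealing the clusters that meet a hyperplane splits $G$ into two independent halves. When all clusters are small, some hyperplane carries only a small fraction of the entropy, and we can apply induction to the halves. An arbitrary distribution $\zeta$ may, however, have large clusters. We reveal these first, and show that their share of the loss pays for their share of the entropy. The two steps use separate terms of a chain rule, so their constants do not accumulate over the scales. Each step leaves a small additive error, which we remove before passing to the next scale.

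We begin with the chain rule. Let $\mathcal L=\mathcal L(A)$ be any rule that selects a union of clusters of $A$. Let $\zeta^L$ be the law under $\zeta$ of the configuration on $G\setminus L$, given $\mathcal L=L$. Define
\[
H^0=\sum_L\zeta(\mathcal L=L)\log\frac{\zeta(\mathcal L=L)}{\rho(L\sub A)},\qquad
\Delta^0=\sum_{L,y}\P_\zeta(\mathcal L=L,Y=y)\log\frac{\P_\zeta(\mathcal L=L\mid Y=y)}{\P_\rho(L\sub A\mid Y=y)} .
\]
Then
\begin{equation}\label{eq:chain}
H_G(\zeta)=H^0+\E_\zeta\big[H_{G\setminus\mathcal L}(\zeta^{\mathcal L})\big],\qquad
\Delta_G(\zeta)=\Delta^0+\E_\zeta\big[\Delta_{G\setminus\mathcal L}(\zeta^{\mathcal L})\big].
\end{equation}
The first identity follows from~\eqref{eq:present}. For the second, let $A'$ and $Y'$ be the configuration and the output on $G\setminus L$. By (D1), on the event $L\sub A$ the part of $Y$ inside $L$ is independent of $(A',Y')$ given $s$. Hence, when $\mathcal L(A)=L$,
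\[
\P_\zeta(A\mid Y)=\P_\zeta(\mathcal L=L\mid Y)\,\P_{\zeta^L}(A'\mid Y'),\qquad
\P_\rho(A\mid Y)=\P_\rho(L\sub A\mid Y)\,\P_{\rho_{G\setminus L}}(A'\mid Y'),
\]
and we substitute these in~\eqref{eq:loss}. Note that the events $\{\mathcal L=L\}$ and $\{L\sub A\}$ may differ, in which case $H^0$ and $\Delta^0$ can be negative.

The proofs of the next two lemmas are deferred to Sections~\ref{sec:large} and~\ref{sec:tight}.

\begin{lemma}\label{lem:large}
There exist $c_0\in(0,1/2]$, $c>0$, $r_0$ and $\ell_0$, depending only on $d,p,q$, such that the following holds. Suppose that $r\ge r_0$, $\ell\ge\ell_0$ and $|V|\le\ell^{4d}$. Let $\mathcal L$ be the union of all clusters with at least $\ell$ vertices. Then, for every $\zeta$,
\[
\Delta^0\ge c_0\max\{H^0,0\}-e^{-c\ell}.
\]
\end{lemma}

\begin{lemma}\label{lem:tight}
There is an absolute constant $C_*$ with the following property. Let $\delta\in[0,1/2]$ and $\eps\in(0,1)$. If a channel satisfies $\Delta(\zeta)\ge\delta H(\zeta\mid\rho)-\eps$ for all $\zeta$, then its rate is at least $\delta-C_*/\log(1/\eps)$.
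\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:grid}]
Assume $r\ge r_0$. The \emph{width} of $G$ in a direction is the largest difference between the corresponding coordinates of two of its vertices. For $0\le i\le d$, let $\mathcal G(w,i)$ be the class of subgraphs of $\Z^d$ with width at most $w$ in the first $i$ directions and at most $2w/3$ in the others. Put
\[
\delta(w,i)=\min\Big\{c_0,\ \inf_{G\in\mathcal G(w,i)}\delta(G)\Big\}.
\]
We claim that there is $w_1=w_1(d,p,q)$ such that
\begin{equation}\label{eq:rec}
\delta(w,i)\ge\delta(w,i-1)-Cw^{-1/3}\qquad\text{for }w\ge w_1,\ 1\le i\le d.
\end{equation}
Let $G\in\mathcal G(w,i)$, $\ell=\lceil w^{1/3}\rceil$ and $\delta'=\delta(w,i-1)$. Then $|V|\le\ell^{4d}$. By translation, we may assume that the $i$-th coordinates of the vertices of $G$ lie in $[0,w]$.

Suppose first that, under $\zeta$, all clusters have fewer than $\ell$ vertices. Choose $\ell$ integers $t_j\in[w/3,2w/3]$ spaced $3\ell$ apart. Let $\mathcal L_j$ be the union of the clusters that meet the hyperplane $\{v_i=t_j\}$. For each possible value $L$ of $\mathcal L_j$, the events $\{\mathcal L_j=L\}$ and $\{L\sub A\}$ coincide. So the corresponding terms $H^0_j$ and $\Delta^0_j$ are nonnegative, being a relative entropy and an average of relative entropies.

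Under $\zeta$, the subgraphs $\mathcal L_j$ are at mutual distance at least $\ell$. The relative entropy of the vector $(\mathcal L_j)_j$ is at most $H_G(\zeta)$. Lemma~\ref{lem:ratio} and the subadditivity of Shannon entropy therefore give
\[
\sum_{j=1}^\ell H^0_j\le H_G(\zeta)+2|V|e^{-\gamma\ell}\le H_G(\zeta)+e^{-c\ell}.
\]
Fix $j$ for which $H^0_j$ is smallest. The graph $G\setminus\mathcal L_j$ consists of two members of $\mathcal G(w,i-1)$ with no edges between them. By (D1) and Lemma~\ref{lem:tensor}, its rate is at least $\delta'$. Hence~\eqref{eq:chain} yields
\begin{equation}\label{eq:small}
\Delta_G(\zeta)\ge\delta'\big(H_G(\zeta)-H_j^0\big)\ge\delta'(1-1/\ell)\,H_G(\zeta)-e^{-c\ell}.
\end{equation}

Now let $\zeta$ be arbitrary, and let $\mathcal L$ be as in Lemma~\ref{lem:large}. Each $G\setminus L$ belongs to $\mathcal G(w,i)$, and each $\zeta^L$ has only clusters with fewer than $\ell$ vertices. So~\eqref{eq:small} applies to $\zeta^L$. Combining it with~\eqref{eq:chain}, Lemma~\ref{lem:large} and $\delta'\le c_0$, we get
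\[
\Delta_G(\zeta)\ge\delta'(1-1/\ell)\,H_G(\zeta)-2e^{-c\ell}\qquad\text{for all }\zeta.
\]
Lemma~\ref{lem:tight} gives $\delta(G)\ge\delta'-C/\ell$, which proves~\eqref{eq:rec}.

Since $\delta(w,0)=\delta(2w/3,d)$, we can sum~\eqref{eq:rec} over $i$ and over the scales $w=(3/2)^jw_0$, $j\ge1$, for any $w_0\ge w_1$. Thus every finite $G$ satisfies
\[
\delta(G)\ge\delta(w_0,d)-Cw_0^{-1/3},
\]
where $C$ does not depend on $r$. Fix $w_0$ such that $Cw_0^{-1/3}\le c_0/2$, and only then fix $r\ge\max\{r_0,2d(w_0+1)\}$. The grid misses a given graph in $\mathcal G(w_0,d)$ with probability at least $1/2$, and in that case $Y$ carries no information about $A$. Therefore $\delta(w_0,d)=c_0$, and $\delta(G)\ge c_0/2$ for all $G$.
\end{proof}

\subsection{Proofs of main results}

\begin{proof}[Proof of Theorem~\ref{thm:fact}]
Combine Lemmas~\ref{lem:grid} and~\ref{lem:compare}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
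The contraction and the upper bound follow from Theorem~\ref{thm:fact} and Lemma~\ref{lem:mix}. The lower bound is Theorem~\ref{thm:lower}.
\end{proof}

\subsection{Large clusters: proof of Lemma~\ref{lem:large}}\label{sec:large}

We look for a feature of a union of large clusters that the channel produces with probability bounded below, but that is exponentially unlikely in equilibrium whatever the value of $Y$.

Tile $\Z^d$ by the \emph{blocks} $B_x=mx+\{0,\dots,m-1\}^d$, $x\in\Z^d$. Let $B'_x$ and $B''_x$ be the concentric cubes made of $3^d$ and $5^d$ blocks. For a set of edges $A$, let $k_x(A)$ be the maximal number of edge-disjoint paths in $A$ from $B_x$ to the complement of $B'_x$. It is at most $k_*:=2dm^d$.

\begin{lemma}\label{lem:tail}
For every $\theta>0$ there exists $m$ such that $\rho^1_{B''_x}(k_x\ge k)\le\theta^k$ for all $k\ge1$.
\end{lemma}

\begin{proof}
We use an argument of Grimmett and Piza~\cite{GP}. Let $\pi_u$ be the wired measure on $B''_x$ with edge parameter $u$. We may assume that the event $\mathcal A=\{k_x\ge k\}$ is not empty. Let $h(A)$ be the least number of edges whose addition puts $A$ in $\mathcal A$. The function $|A|+h(A)$ is increasing and $h$ vanishes on $\mathcal A$. So the FKG inequality gives $\Cov(|A|,\mathbf 1_{\mathcal A})\ge\pi_u[h]\,\pi_u(\mathcal A)$, and
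\[
\frac d{du}\log\pi_u(\mathcal A)=\frac{\Cov(|A|,\mathbf 1_{\mathcal A})}{u(1-u)\,\pi_u(\mathcal A)}\ge4\,\pi_u[h].
\]

Fix $p'\in(p,p_c(q))$ and an integer $J$ with $e^{-2(p'-p)J}\le\theta$. Take $m$ to be a multiple of $J$. For $0\le j\le J$, let $S_j$ be the set of vertices within distance $jm/J$ of $B_x$. For $j\ge1$, the $j$-th \emph{shell} consists of the edges contained in $S_j$ but not in $S_{j-1}$. A \emph{crossing} of it is a path in the shell from $S_{j-1}$ to a vertex at distance $jm/J$ from $B_x$.

Every path counted by $k_x$ contains a crossing of every shell, and the shells are disjoint. So $h(A)$ is at least $k$ times the number of shells that have no open crossing. By Theorem~\ref{thm:drt} at $p'$, with constant $\gamma'$, a shell has an open crossing with probability at most $(3m)^de^{-\gamma'm/J}$ for all $u\le p'$. For large $m$ this is at most $1/2$, and then $\pi_u[h]\ge kJ/2$. Integrating from $p$ to $p'$ gives $\pi_p(\mathcal A)\le e^{-2(p'-p)Jk}$.
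\end{proof}

Call a subgraph $L$ of $G$ \emph{large} if each of its components has at least $\ell$ vertices; the empty graph is included. Let $N(L)$ be the set of blocks that meet $L$. Put
\[
K=3^d,\qquad a=\frac1{2Kq^K}.
\]
Let $W_k(L,Y)$ be the number of blocks $x$ such that $B''_x$ misses the grid and $k_x(L-R)\ge k$. We say that a nonempty $L$ is \emph{hidden} from $Y$ if
\[
W_k(L,Y)\ge a^k|N(L)|\quad\text{for some }k\in\{1,\dots,k_*\}.
\]

\begin{lemma}\label{lem:hidden}
There exist $m$ and $\ell_0$, depending only on $d,p,q$, such that the following holds with $c_1=a^{k_*}$ whenever $r\ge10dm$, $\ell\ge\ell_0$ and $|V|\le\ell^{4d}$.
\begin{enumerate}
\item For every $A$ and every nonempty large $L\sub A$, one has $\nu(L\text{ is hidden from }Y\mid A)\ge c_1$.
\item For every $t\ge1$ and every value of $Y$,
\[
\nu\big(\text{some large $L\sub A$ with $|N(L)|=t$ is hidden from $Y$}\;\big|\;Y\big)\le k_*e^{-c_1t/2}.
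\]
\end{enumerate}
\end{lemma}

\begin{proof}
We start with part 1. Let $t_k$ be the number of blocks with $k_x(L)\ge k$. If $\ell>(3m)^d$, then $t_1=|N(L)|$. Choose $k\ge1$ to maximize $(2K)^kt_k$. Then
\[
t_k\ge(2K)^{1-k}t_1\qquad\text{and}\qquad Kt_{k+1}\le t_k/2 .
\]
So there are at least $t_k/2$ blocks $x$ such that $k_x(L)\ge k$, and $k_y(L)\le k$ for each of the $K$ blocks $B_y\subset B'_x$.

Fix such an $x$. By Menger's theorem, applied to each $B_y$, there are at most $Kk$ edges of $L$ whose removal separates $B'_x$ from the complement of $B''_x$ in $L$. By (D2), these edges are all unmarked with probability at least $q^{-Kk}$. Independently, the grid misses $B''_x$ with probability at least $1-5dm/r\ge1/2$. When both events occur, every marked component in $L$ that meets $B_x'$ stays inside $B''_x$, and so is not part of $R$. Then $k_x(L-R)=k_x(L)\ge k$. It follows that
\[
\nu[W_k\mid A]\ge\tfrac14\,q^{-Kk}(2K)^{1-k}t_1=\tfrac K2\,a^kt_1\ge2a^kt_1 .
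\]
Since $W_k\le t_1$, we have $W_k\ge a^kt_1$ with probability at least $a^k\ge c_1$.

For part 2 we use a covering argument from the study of greedy lattice animals~\cite{CGGK}. We claim that there is $C_1=C_1(d)\ge1$ with the following property. If $b\ge1$ is an integer and $\ell$ is large in terms of $b$ and $m$, then for each $t$ there is a family of at most $e^{C_1t/b}$ sets, each of at most $C_1tb^{d-1}$ blocks, such that every $N(L)$ of size $t$ with $L$ large is contained in one of them.

To see this, note that each connected component of $N(L)$ has at least $\ell/m^d\ge b$ blocks. So there are at most $tm^d/\ell$ components. Traverse a spanning tree of each one, and record every $b$-th block index of the walk, rounded down to $b\Z^d$. This gives at most $3t/b$ records, and every block index of $N(L)$ is within distance $2b$ of a record. Within a component, each record leaves at most $3^d$ choices for the next. Adding symbols for ``new component'' and ``end'', the number of possible lists of records is at most $(3^d+2)^{3t/b}\,|V|^{tm^d/\ell}$. The last factor is at most $e^{t/b}$ for large $\ell$, which proves the claim.

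Now let $m$ be given by Lemma~\ref{lem:tail} with
\[
\theta=\frac{a^d}{4e^{5^d}(5C_1)^d}.
\]
Call a block $x$ \emph{$k$-bad} if $B''_x$ misses the grid and $k_x(A-R)\ge k$. The blocks split into $5^d$ classes, within each of which the cubes $B''_x$ are disjoint. By part 2 of Lemma~\ref{lem:cond}, given $Y$, the $k$-bad blocks in one class are dominated by independent Bernoulli$(\theta^k)$ variables. By H\"older's inequality, the number $U$ of $k$-bad blocks in a fixed set $Q$ satisfies
\[
\nu[e^U\mid Y]\le\exp\big(e^{5^d}\theta^k|Q|\big).
\]
Use the covering with $b=\lceil4C_1a^{-k}\rceil\le5C_1a^{-k}$. Given $Y$, the probability that some set of the family contains at least $a^kt$ blocks that are $k$-bad is at most
\[
\exp\big(C_1t/b-a^kt+e^{5^d}\theta^kC_1tb^{d-1}\big)\le e^{-a^kt/2}.
\]
If $L\sub A$, every block counted by $W_k(L,Y)$ lies in $N(L)$ and is $k$-bad. Summing over $k\le k_*$ proves part 2. Only $k_*$ values of $b$ were used, so $\ell_0$ depends only on $d,p,q$.
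\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:large}]
Take $r_0=10dm$. For large $L$, define
\[
F(L,Y)=\frac{c_1}4\,|N(L)|\Big(\mathbf 1(L\text{ is hidden from }Y)-\frac{c_1}2\Big),
\]
with $F=0$ when $L$ is empty. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\Delta^0\ge\E_\zeta[F(\mathcal L,Y)]-\log\max_y\sum_{L\text{ large}}\P_\rho(L\sub A\mid Y=y)\,e^{F(L,y)}.
\end{equation}
Part 1 of Lemma~\ref{lem:hidden} shows that the first term is at least $\frac{c_1^2}8\,\E_\zeta|N(\mathcal L)|$. On the other hand, by~\eqref{eq:finite},
\[
H^0\le C\,\E_\zeta|V(\mathcal L)|\le Cm^d\,\E_\zeta|N(\mathcal L)|.
\]
So the first term in~\eqref{eq:jensen} is at least $c_0\max\{H^0,0\}$ for a suitable $c_0\le1/2$.

The sum in~\eqref{eq:jensen} is the conditional expectation, given $Y=y$, of the sum of $e^{F(L,y)}$ over all large $L\sub A$. Such an $L$ with $|N(L)|=t$ consists of at most $tm^d/\ell$ clusters, each of which is specified by one vertex. For a given $A$ there are therefore at most $(|V|+1)^{tm^d/\ell}$ of them. By part 2 of Lemma~\ref{lem:hidden}, the sum is at most
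\[
1+\sum_{t\ge\ell/m^d}(|V|+1)^{tm^d/\ell}\Big(e^{-c_1^2t/8}+k_*e^{c_1t/4}e^{-c_1t/2}\Big).
\]
Since $|V|\le\ell^{4d}$, this is at most $1+e^{-c\ell}$ for large $\ell$.
\end{proof}

\subsection{Removing the additive error: proof of Lemma~\ref{lem:tight}}\label{sec:tight}

As in~\cite{BT,CMS}, we use the equation satisfied by an optimizer. If the lemma failed, the optimizer would have very small entropy. We raise it to a power for which the additive error is negligible, and obtain a contradiction.

\begin{proof}[Proof of Lemma~\ref{lem:tight}]
In this proof $\E=\E_\rho$, and all constants are absolute. We may assume that all transition probabilities of the channel $A\to W$ are positive. Indeed, discard the outputs that never occur, and replace $W$ with a small probability by an independent sample from $\rho_W$. This preserves the hypothesis, and the conclusion passes to the limit for each fixed $\zeta$.

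Let $\eta=1-\delta\ge1/2$, let $\eta_*=\sup_{\zeta\ne\rho}H(\zeta_W\mid\rho_W)/H(\zeta\mid\rho)$, and put $\kappa=\eta_*/\eta\le2$. Suppose for a contradiction that
\begin{equation}\label{eq:contra}
\kappa-1\ge C_*/\log(1/\eps).
\end{equation}
Then $\eps\le e^{-C_*}$, so $\theta:=\eps^{1/20}$ is as small as we wish if $C_*$ is large.

There exist functions $u=u(A)\not\equiv0$ and $v=v(W)$ with
\begin{equation}\label{eq:EL}
\E[v\mid A]=\eta_*u,
\end{equation}
for which one of the following holds:
\begin{itemize}
\item[(i)] $\E u=0$, $\ v=\E[u\mid W]$, and $\E v^2=\eta_*\E u^2$;
\item[(ii)] $\E e^u=1$, $\ e^v=\E[e^u\mid W]$, and $\Ent(e^v)=\eta_*\Ent(e^u)$.
\end{itemize}
Indeed, if the supremum is not attained, it is approached as $\zeta\to\rho$. Expanding to second order, $\eta_*$ is then the top eigenvalue of $u\mapsto\E[\E[u\mid W]\mid A]$ on functions of mean zero. This gives (i). Otherwise some $\zeta\ne\rho$ minimizes $\eta_*H(\zeta\mid\rho)-H(\zeta_W\mid\rho_W)$, with value $0$. The second term is smooth on the simplex, while the first has inward derivative $-\infty$ at its boundary. So $\zeta=e^u\rho$ is positive. The Lagrange condition is~\eqref{eq:EL} up to an additive constant, and averaging under $\zeta$ shows that the constant is $0$. This gives (ii).

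Put $D=0$ in case (i) and $D=\Ent(e^u)$ in case (ii). By the hypothesis and~\eqref{eq:contra}, $D\le\eps/(\eta_*-\eta)\le\theta^{10}$. For all real $z$,
\begin{equation}\label{eq:mgf}
1-D\le\E e^{zv}\le\E e^{zu}+D.
\end{equation}
This is Jensen's inequality, except in case (ii) with $0<z<1$. In that case $1\ge\E e^{zv}\ge\E e^{zu}\ge e^{-(1-z)D}$, which also gives~\eqref{eq:mgf}.

Next take $\zeta\propto e^{\kappa zu}\rho$. By~\eqref{eq:EL}, the variational principle for entropy and the hypothesis,
\begin{equation}\label{eq:dual}
\log\E e^{\kappa zu}=\frac{\zeta_W[zv]}\eta-H(\zeta\mid\rho)
\le\frac{H(\zeta_W\mid\rho_W)+\log\E e^{zv}}\eta-H(\zeta\mid\rho)
\le\frac{\eps+\log\E e^{zv}}\eta .
\end{equation}
Let $g(z)=\E\cosh(zu)-1$ and $\tilde g(z)=\E\cosh(zv)-1$, so that $\tilde g\le g+\theta^{10}$. Fix $t>0$ with $g(t)=\theta^5$. For $0\le z\le t$, \eqref{eq:mgf} shows that $\E e^{\pm zv}=1+O(\theta^5)$. Exponentiating~\eqref{eq:dual} at $\pm z$ and averaging, we obtain
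\begin{equation}\label{eq:growth}
g(\kappa z)\le\tilde g(z)/\eta+O(\theta^{10}),\qquad0\le z\le t.
\end{equation}
In particular, $g(\kappa t)\le3g(t)$.

Let $\sigma^2=\E u^2$ and $M(z)=2g(z)/(\sigma^2z^2)$. Since $2(\cosh y-1)/y^2=\int_{-1}^1(1-|x|)e^{xy}\,dx$, the function $M$ is log-convex with $M(0)=1$. Hence $M(t)^\kappa\le M(\kappa t)\le3M(t)$. By~\eqref{eq:contra}, $M(t)\le3^{1/(\kappa-1)}\le1/\theta$ once $C_*\ge22$. In other words,
\begin{equation}\label{eq:var}
\sigma^2t^2/2\ge\theta\,g(t)=\theta^6 .
\end{equation}
The power series of $\cosh$ gives
\[
g(\kappa\theta t)\ge\kappa^2\theta^2t^2\sigma^2/2,\qquad
\tilde g(\theta t)\le\theta^2t^2\,\E v^2/2+\theta^4\tilde g(t).
\]
Insert these bounds in~\eqref{eq:growth} at $z=\theta t$, and divide by $\theta^2t^2\sigma^2/2\ge\theta^8$. As $\tilde g(t)\le2\theta^5$, this yields
\begin{equation}\label{eq:final}
\kappa^2\le\frac{\E v^2}{\eta\sigma^2}+O(\theta).
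\end{equation}

We claim that $\E v^2\le(\eta_*+O(\theta))\sigma^2$. Only case (ii) needs a proof. Let $\phi(y)=ye^y-e^y+1$, so that $\E\phi(u)=D$ and $\E\phi(v)=\eta_*D$. Put $\tau=\min\{1,\theta t\}$. By~\eqref{eq:var},
\[
\tau^4\,\E u^4\le24(\tau/t)^4g(t)\le12\,\theta\tau^2\sigma^2 .
\]
Since $\phi(y)\ge c\min\{y^2,1\}\ge c(\tau^2y^2-\tau^4y^4)$, it follows that $\tau^2\sigma^2=O(D)=O(\theta^{10})$. By~\eqref{eq:var}, this rules out $\tau=\theta t$. So $\sigma^2=O(\theta^{10})$, and then~\eqref{eq:var} gives $1/t=O(\theta^2)$ and $g(t)/t^3=O(\theta\sigma^2)$. As $t\ge2$,
\[
|\phi(y)-y^2/2|\le|y|^3e^{|y|}\le C\,t^{-3}\big(\cosh(ty)-1\big).
\]
Therefore $D=\sigma^2/2+O(\theta\sigma^2)$ and $\eta_*D=\E v^2/2+O(\theta\sigma^2)$, which proves the claim.

Now~\eqref{eq:final} reads $\kappa^2\le\kappa+O(\eps^{1/20})$. This contradicts~\eqref{eq:contra} if $C_*$ is large enough. Hence $\eta_*-\eta\le C_*/\log(1/\eps)$, as required.
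\end{proof}

\section{A lower bound for the CM dynamics}\label{sec:lower}

\begin{theorem}\label{thm:lower}
For all $d\ge2$, $q>1$ and $p\in(0,1)$, on an $n$-vertex cube of $\Z^d$ one has $\tmix(CM)=\Omega(\log n)$.
\end{theorem}

\begin{proof}
Let $w=n^{1/d}$. Start from the configuration whose open edges are exactly those parallel to the first axis. Its clusters are $w^{d-1}$ lines. An inactive cluster is still a cluster after the step. So the number of lines that are never activated in $t$ steps is binomial with parameters $w^{d-1}$ and $(1-1/q)^t$. For $t\le c\log n$ with $c$ small, some line is therefore fully open with probability $1-o(1)$. Under $\rho$, this event has probability at most $w^{d-1}p^{w-1}=o(1)$.
\end{proof}

\section{Entropy decay for other dynamics}\label{sec:other}

\subsection{The Glauber dynamics}

\begin{proof}[Proof of Theorem~\ref{thm:lsi}]
Use the freezing decoration, for which $\nu(\cdot\mid X)$ is a product measure over the edges. Let $A_{-e}$ be the configuration outside $e$. Entropy tensorizes for product measures, and conditioning on less can only increase the mean conditional entropy. So Theorem~\ref{thm:fact} gives
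\[
\Ent_\rho(f)\le C\sum_{e}\nu[\Ent_\nu(f\mid X,A_{-e})]\le C\sum_e\rho[\Ent_\rho(f\mid A_{-e})].
\]
Given $A_{-e}$, the edge $e$ is open with probability $p$ or $\hat p$. The log-Sobolev inequality for these two Bernoulli laws gives $\Ent_\rho(f\mid A_{-e})\le C\Var_e(\sqrt f)$.
\end{proof}

\subsection{The SW dynamics at low temperature}

Take spins in $\Z/q\Z$ on the square $\{0,\dots,w\}^2$, with all boundary spins equal to $0$. The Potts measure $\mu$ gives a configuration $\sigma$ a factor $e^{-\beta}$ for each edge whose endpoints disagree. An SW step retains each edge whose endpoints agree with probability $1-e^{-\beta}$. It then chooses a new configuration uniformly among those that vanish on the boundary and agree across every retained edge.

\begin{proof}[Proof of Theorem~\ref{thm:sw}]
Let $G$ be the $w\times w$ grid graph whose vertices are the unit faces of the square. Its edges cross exactly those edges of the square that do not lie along the boundary. Assign to an oriented edge of $G$ the spin on its left minus the spin on its right. This is the usual bijection between spin configurations that vanish on the boundary and flows $X$ on $G$.

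Let $A$ be the set of edges of $G$ that cross an edge which is not retained. Then $A$ contains the support of $X$, and contains every other edge independently with probability $e^{-\beta}$. The new spin configuration corresponds to a uniform flow vanishing outside $A$. By~\eqref{eq:jointflow}, an SW step thus samples $A$ from $\nu(\cdot\mid X)$ and then a new flow from $\nu(\cdot\mid A)$, where $p$ is defined by $\hat p=e^{-\beta}$. The law of $X$ under $\nu$ is $\mu$.

This value of $p$ satisfies $p/(1-p)=q/(e^\beta-1)<\sqrt q$. Since $p_c(q)=\sqrt q/(1+\sqrt q)$ on $\Z^2$~\cite{BD}, we have $p<p_c(q)$. Let $\xi$ be the law of the current spins, and let $\zeta$ be the resulting law of $A$. By Theorem~\ref{thm:fact} for the flow decoration, and because a channel cannot increase relative entropy,
\[
H(\xi\PSW\mid\mu)=H(\zeta_X\mid\rho_X)\le(1-1/C)\,H(\zeta\mid\rho)\le(1-1/C)\,H(\xi\mid\mu).
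\]
Every initial state has relative entropy $O(n)$, so Pinsker's inequality gives $\tmix(SW)=O(\log n)$.
\end{proof}

\end{document}
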